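# Infinite-time pinch-off in thin-film flows driven by a boundary pressure: the critical mobility and the drainage laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the thin-film equation $h_t+(h^nh_{xxx})_x=0$ on $(-1,1)$, with $h=1$ and $h_{xx}=P>2$ at both ends. It is known that no solution remains positive for all time if $n<1/2$. Bertozzi, Brenner, Dupont and Kadanoff predicted that for larger $n$ the film can drain for ever through two shrinking necks. We prove this for every $P>2$ and every $n>1/2$, $n\neq2$, and we obtain the limiting profiles and the exact rate of thinning. In particular, the exponent $1/2$ is sharp. The proof combines a phase-plane analysis of the neck with a matching argument in complex time.

## 1 Introduction.

When a drop or a bubble is pressed against a wall, the liquid between them does not leave uniformly. Part of it is trapped, and it escapes slowly through a neck whose resistance grows as it becomes thinner (see [13]). A standard model of this process is
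$$h_t+(h^nh_{xxx})_x=0,\qquad -1<x<1,\tag{1.1}$$
$$h(\pm1,t)=1,\qquad h_{xx}(\pm1,t)=P.\tag{1.2}$$
Here $h$ is the thickness of the film and $P$ is an applied pressure. The exponent $n=3$ corresponds to a viscous film without slip, and $n=1$ to a Hele-Shaw cell. If $P>2$ there is no positive steady state. The non-negative state of least energy is
$$h_P(x)=\frac P2(|x|-x_0)_+^2,\qquad x_0=1-\sqrt{2/P},$$
which is dry on an interval. The question is whether the film must break in finite time, or whether it can approach $h_P$ while remaining positive.

Constantin et al. [6] gave numerical and formal evidence for the second possibility when $n=1$. Bertozzi, Brenner, Dupont and Kadanoff [5] studied general $n$ by the same means. They predicted infinite-time singularities for $n>1/2$, with a different structure on each side of $n=2$. The formal laws for $n=3$ go back to Jones and Wilson [13].

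The rigorous results are less detailed. Beretta, Bertsch and Dal Passo [2] proved that positivity is always lost in finite time if $n<1/2$. Constantin, Elgindi, Nguyen and Vicol [7] proved for $n=1$ that every solution pinches off in finite or infinite time, without deciding between the two. For large $n$, entropy estimates exclude finite-time rupture ($n\ge4$ in [4], $n\ge7/2$ in [5]), but they do not identify the rate or the profile. We refer to [12] for a recent account, and for finite-time rupture without forcing when $n<1$. To our knowledge, neither the sharpness of the exponent $1/2$ nor the predicted drainage laws for this range of mobilities have been established.

We prove that for every $P>2$ and every $n>1/2$, $n\ne2$, problem (1.1)-(1.2) has a smooth positive global solution with
$$\min_x h(x,t)\sim C\,t^{-\frac{2(n+1)}{n(2n-1)}}\quad(\tfrac12<n<2),\qquad \min_x h(x,t)\sim C\,t^{-\frac1{n-1}}\quad(n>2).\tag{1.3}$$
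Theorem 3 also identifies the constants and the limiting shapes. We do not treat the borderline values $n=1/2$ and $n=2$, and we do not prove that these solutions are stable.

Our starting point is the method of Cuesta and Velázquez [9] for the steady drainage equation $(\Phi'''+1)\Phi^3=1$. They describe the thin parts of a solution by a separatrix of the planar system associated with
$$U^nU'''=1,\tag{1.4}$$
in their case with $n=3$, and they match it rigorously to the thick parts. We carry out such a matching for the evolution problem.

The main new difficulty is that the neck evolves on a very short time scale and its linearisation is not self-adjoint. It might have unstable or purely oscillatory modes. We therefore work with functions that are holomorphic in a sector of complex times, where each such mode can be integrated from infinity along a suitable direction. This device comes from the theory of irregular singular points of ODEs [14]. We also borrow the successive solution of inner and outer problems from the gluing method (see e.g. [8]). The hodograph variable and the weighted coercivity estimates are of the type used for contact lines in [10].

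The paper is organised as follows. Section 2 gives the formal description. Section 3 contains the main theorem and its proof. A lemma on evolution equations in complex time is proved in Appendix 1, and the profiles are constructed in Appendix 2.

## 2 Drainage: The formal description

From now on $P>2$, $n>1/2$ and $n\ne2$. We set
$$\alpha=\max\Big\{1,\frac3{n+1}\Big\},\qquad \gamma=2n-3+\alpha>0 .$$
We consider even solutions. For $x>x_0$ the film is close to $h_P$. Near $x_0$ it forms a neck $h\approx\ell^2U((x-x_0)/\ell)$ of width $\ell(t)$, which carries the flux $\ell^{2n-1}$. The two lemmas of this section are proved in Appendix 2.

**Lemma 1 (The neck).** *Equation (1.4) has a positive convex solution on $\mathbb R$ with the following properties, for some $c_0,\sigma,\theta>0$. It extends holomorphically to $|\operatorname{Im}\xi|<\theta(1+|\operatorname{Re}\xi|)$, and in this region*
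$$U=c_0(-\xi)^\alpha\big(1+O(|\xi|^{-\sigma})\big)\ \text{ as }\operatorname{Re}\xi\to-\infty,\qquad U=\frac P2\xi^2+O(|\xi|^{\bar\mu-\sigma})\ \text{ as }\operatorname{Re}\xi\to\infty .$$
*Here $\bar\mu=\frac52-n$ if $n\le1$, and $\bar\mu=1$ if $n>1$.*

Matching requires $h\approx\ell^{2-\alpha}F(x)$ for $|x|<x_0$, with $F\sim F_0:=c_0(x_0-x)^\alpha$ as $x\to x_0$. If $n>2$, the trapped liquid relaxes faster than it drains, and we take
$$F(x)=\frac{c_0}{2x_0}(x_0^2-x^2).$$
If $n<2$ the two time scales agree, and $F$ is a separable profile. Such profiles were studied in [3]. We include a proof of the version that we need.

**Lemma 2 (The central region).** *If $n<2$, there is a smooth, even, positive function $F$ on $(-x_0,x_0)$ such that*
$$(F^nF''')'=F\Big/\int_0^{x_0}F\,dx,\qquad |(F-F_0)^{(k)}|\le C(x_0-x)^{\alpha+\sigma-k}\quad(0\le x<x_0,\ k\le5)$$
*for some $\sigma>0$.*

In both cases let $M=\int_0^{x_0}F\,dx$. Conservation of mass gives $\frac{d}{dt}(M\ell^{2-\alpha})=-\ell^{2n-1}$, and we therefore define
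$$\ell(t)=\Big(\frac{(2-\alpha)M}{\gamma t}\Big)^{1/\gamma}.\tag{2.1}$$
For $n<2$, the function $\ell^{2-\alpha}F$ solves (1.1) exactly. The exponents in (1.3) are those of $\ell^2$.

## 3 Drainage: The rigorous construction

**Theorem 3.** *Let $P>2$, $n>1/2$ and $n\neq2$. There exist an even positive solution $h\in C^\infty([-1,1]\times[0,\infty))$ of (1.1)-(1.2), a function $x_*(t)\to x_0$ and a constant $c>0$ such that, as $t\to\infty$,*
$$h\to h_P\ \text{ uniformly},\qquad \ell^{\alpha-2}h\to F\ \text{ in }C^3_{loc}(-x_0,x_0),$$
$$\ell^{-2}h(x_*(t)+\ell\xi,t)\to U(\xi)\ \text{ in }C^3_{loc}(\mathbb R),\qquad \min_xh=\ell^2\big(\min_{\mathbb R}U+O(t^{-c})\big).$$

**Remark 4.** No positive global solution exists for $0<n<1/2$ by [2], so the threshold is sharp. For completeness we give a short argument. The energy $\int(h_x^2/2+Ph)\ge0$ decreases at the rate $\int h^nh_{xxx}^2$. A positive solution cannot have $h_{xx}\geq2$ everywhere. On the largest interval $I$ ending at $1$ on which $h_{xx}>2$, we have $h\ge(x-\bar x)^2$, where $\bar x$ minimises $h$ on $\bar I$. Hence
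$$(P-2)^2\le\int_Ih^{-n}\int_Ih^nh_{xxx}^2\le C\int h^nh_{xxx}^2,$$
and the energy is exhausted in finite time.

We divide the proof of Theorem 3 into several lemmas.

### 3.1 The approximate solution

We use the variable $y=x-x_0\in[-x_0,L]$, where $L=1-x_0$, and primes denote derivatives in $y$. Perturbations belong to $H^4$ and satisfy
$$w'=w'''=0\ \text{ at }y=-x_0,\qquad w=w''=0\ \text{ at }y=L.\tag{3.1}$$
We decrease $\sigma$ so that $\sigma<\min\{\frac12,\gamma,|n-2|,n-\frac12\}$. We fix $0<\kappa\le\sigma/20$, sufficiently small in terms of $n$, and set
$$\mu_-=\alpha-\kappa,\qquad \mu_+=\tfrac52-n\ \ (n\le1),\qquad \mu_+=1-\kappa\ \ (n>1).$$

Time is complex, with $|t|$ large and $|\arg t|\le\delta_1$ for a small $\delta_1$. Every quantity built from the profiles is holomorphic in $t$, and its bounds hold in a slightly larger sector. By Cauchy's estimate, applying $t\partial_t$ does not change these bounds.

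Let $\varepsilon=|\ell|$ and $r=|y|+\varepsilon$. We write $g=O_k(b)$ if $|g^{(j)}|\le Cbr^{-j}$ for $j\le k$. The size of the film, the size of the perturbations and the local relaxation time are
$$\bar h=\begin{cases}\varepsilon^2(r/\varepsilon)^\alpha,&y<0,\\ r^2,&y>0,\end{cases}\qquad \rho=\varepsilon^2(r/\varepsilon)^{\mu_\pm}\ \ (\pm y>0),\qquad \Theta=r^4\bar h^{-n}.$$
Observe that $\rho\le\bar h$. With $m_-=n\alpha$ and $m_+=2n$ we have
$$\Theta/|t|\asymp\varepsilon^{1+\alpha}(r/\varepsilon)^{4-m_\pm}.\tag{3.2}$$
This equals $r^{1+\alpha}$ if $n<2$ and $y<0$. In all other cases it is $O(\varepsilon^\sigma)$.

Let $\|\cdot\|$ be the norm of $L^2(dy/r)$, and define
$$\|w\|_{X_0}=\sum_{k=0}^4\|r^kw^{(k)}/\rho\|,\qquad\|f\|_{Y_0}=\|\Theta f/\rho\|,\qquad I(f)=\int_{-x_0}^0f\,dy.$$
Sobolev's inequality on dyadic intervals gives $w=O_3(\rho\|w\|_{X_0})$. We put
$$\|f\|_Y=\|f\|_{Y_0}\ \ (n<2),\qquad\|f\|_Y=\|f\|_{Y_0}+\varepsilon^{1-2n}|I(f)|\ \ (n>2).$$

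Let $\chi=(y/(y-\ell))^7$ for $y<0$ and $\chi=0$ for $y\ge0$. This cut-off is holomorphic in $t$, and $1-\chi=O_5(\varepsilon/r)$ for $y<0$. We define
$$H=V+\ell^{2-\alpha}\chi(F-F_0)+H_b,\qquad V=\ell^2U(y/\ell).$$
Here $H_b$ is a linear combination of four fixed smooth functions supported near the end points. Its coefficients are chosen so that $H'=H'''=0$ at $-x_0$, and $H=1$, $H''=P$ at $L$.

**Lemma 5.** *We have $|H|\asymp\bar h$, the argument of $H$ is small, and*
$$\begin{aligned}H&=V+O_5(\bar hr^\sigma)&&(y<0),\\ H&=\ell^{2-\alpha}F+O_5\big(\bar h(\varepsilon/r)^\sigma\big)&&(y<-\varepsilon),\\ H&=\tfrac P2y^2+O_5\big(\rho(\varepsilon/r)^{\sigma-\kappa}\big)&&(y>0).\end{aligned}\tag{3.3}$$
*The error $\mathcal E=H_t+(H^nH''')'$ satisfies*
$$\mathcal E=O_1(\varepsilon^{\sigma/2}\bar h/\Theta),\qquad\|\mathcal E\|_Y\le C\varepsilon^{\sigma/3}.\tag{3.4}$$
*If $n>2$, then also*
$$I(H_t)=-\ell^{2n-1}(1+O(\varepsilon^\sigma)),\qquad\|H_t\|_{Y_0}\le C\varepsilon^{\sigma/3},\qquad\|tH_t\|_{X_0}\le C\varepsilon^{-\kappa}.\tag{3.5}$$

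**Proof.** By Lemmas 1 and 2, the coefficients of $H_b$ are $O(\varepsilon^{2-\alpha+\sigma})$ at the left end and $O(\varepsilon^{2-\bar\mu+\sigma})$ at the right end. The same lemmas then give (3.3), and the first two assertions follow.

To estimate $\mathcal E$ for $y<0$ and $r\le\varepsilon^{1/2}$, we compare $H$ with $V$, whose flux is constant. We bound $H_t=O_1(\bar h/|t|)$ by means of (3.2). For $y<0$ and $r\ge\varepsilon^{1/2}$ we compare $H$ with $\ell^{2-\alpha}F$. If $n<2$ this is an exact solution. If $n>2$ it has zero flux, and (3.2) again controls $H_t$. In each case the relative error is $O(\varepsilon^{\sigma/2})$.

For $y>0$ we have $H_t=O_4(\rho(\varepsilon/r)^{\sigma-\kappa}/|t|)$, and the flux is constant outside the support of $H_b$. Thus $\mathcal E=O_1(\varepsilon^{\sigma/2}\rho/\Theta)$ there. Since $\bar h/\rho=(r/\varepsilon)^\kappa$ for $y<0$, all the bounds in $Y_0$ and $X_0$ follow.

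Finally, let $n>2$. Then $I(H)=M\ell(1+O(\varepsilon^\sigma))$, which gives the formula for $I(H_t)$. The flux of $H$ is $0$ at $-x_0$ and $\ell^{2n-1}$ at $0$. Hence $I(\mathcal E)=O(\varepsilon^{2n-1+\sigma})$. ∎

### 3.2 The equation for the perturbation

We look for a solution of the form
$$h(x_0+y+\varphi,t)=H+v,\qquad v=w+\varphi H',\tag{3.6}$$
where $\varphi=\varphi[w]$ depends linearly on the unknown $w$. If $n>1$ we take $\varphi=0$.

If $n\le1$, the neck may be displaced by much more than its width, and $\varphi$ must account for this. Let $\zeta$ be a fixed cut-off, equal to $1$ on $[-2y_1,2y_1]$ and supported in $[-3y_1,3y_1]$, with $y_1$ small. We set
$$a(w)=\frac{\int_0^Lw\,U'(y/\ell)e^{-y/\ell}dy}{\int_0^L\zeta H'\,U'(y/\ell)e^{-y/\ell}dy},\qquad\psi=e^{-(H'/\ell)^2},\qquad\varphi[w]=-\zeta\Big(\psi\,a(w)+\frac{1-\psi}{H'}\,w\Big).$$
The denominator is $\ell^2(\int_0^\infty U'^2e^{-\xi}d\xi+o(1))$, so $|a(w)|\le C\varepsilon\|w\|_{X_0}$. On the support of $\zeta$, for $r/\varepsilon$ large, $H'/\ell$ is almost real and has modulus comparable to $\bar h/(r\varepsilon)\ge(r/\varepsilon)^{1/2}$. Hence, on that support,
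$$\psi=O_4((\varepsilon/r)^k)\ \text{ for every }k,\qquad(1-\psi)/H'=O_4(r/\bar h).\tag{3.7}$$
For the translation $w=\zeta H'$ we have $\varphi=-1$ and $v=0$ on $\{\zeta=1\}$.

For any profile $G$ we write
$$A_Gw=(G^nw'''+nG^{n-1}G'''w)'.$$
Let $\partial=(1+\varphi')^{-1}\partial_y$ and $S(w)=\partial((H+v)^n\partial^3(H+v))$. Equation (1.1) becomes
$$(H+v)_t-\varphi_t\,\partial(H+v)+S(w)=0.$$
To first order, (3.6) says that $h=H+w$. Therefore $dS(0)w=A_Hw+\varphi S(0)'$, and the equation takes the form
$$\mathcal Lw+\mathcal E+\mathcal Q(w)=0,\qquad\mathcal L=\partial_t+\mathcal A,\qquad\mathcal Aw=A_Hw+\varphi[w]\,\mathcal E',\tag{3.8}$$
$$\mathcal Q(w)=S(w)-S(0)-dS(0)w-\varphi_t\big(\partial(H+v)-H'\big).$$

In two ranges of $n$, one mode must be measured separately. We define

- $Z=\ell^{n-1/2}\zeta H'$ and $c(w)=\ell^{1/2-n}a(w)$, if $n\le1$;
- $Z=0$ and $c(w)=0$, if $1<n<2$;
- $Z=tH_t$ and $c(w)=I(w)/I(Z)$, if $n>2$.

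We then set
$$\|w\|_X=\|w-c(w)Z\|_{X_0}+|c(w)|.$$
Whenever we differentiate in time or use Cauchy's estimate in $X$, we do so for the pair $(w-c(w)Z,\,c(w))\in X_0\times\mathbb C$. The norms on such pairs at comparable times are uniformly equivalent.

We also need the weak norm
$$\|g\|_*=\varepsilon^{-b_-}\sup_{y<0}|g|+\varepsilon^{\mu_+-2}\sup_{y>0}|g|,$$
where $b_-=2-\mu_-$ if $n<2$ and $b_-=1$ if $n>2$. By (3.2), $\Theta/(|t|\rho)$ is comparable to a power of $r$ on each side of $0$. Evaluating it at $r=\varepsilon$ and $r\asymp1$ gives $\|g/t\|_Y\le C\|g\|_*$, and
$$\|(1-\chi)g/t\|_{Y}\le C\varepsilon^{\sigma/2}\|g\|_*\ \ (n<2),\qquad\|g/t\|_{Y_0}\le C\varepsilon^{\sigma/2}\|g\|_*\ \ (n>2).\tag{3.9}$$

**Lemma 6.** *The following estimates hold:*
$$\|w\|_X\le C\|w\|_{X_0},\qquad\|\mathcal Aw\|_Y+\|w\|_*\le C\|w\|_X,\qquad\|(\mathcal A-A_H)w\|_Y\le C\varepsilon^{\sigma/2}\|w\|_{X_0}.$$
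*If $\varepsilon^{-\kappa}\|w\|_X$ is small, then $\mathcal Q$ is a holomorphic function of $t$, $w$ and $w_t$, and*
$$\|\mathcal Q(w)\|_Y\le C\varepsilon^{-2\kappa}\|w\|_X\big(\|w\|_X+\|w_t\|_Y\big).\tag{3.10}$$

**Proof.** If $n\le1$, then $|c(w)|\le C\varepsilon^{3/2-n}\|w\|_{X_0}$ and $\|Z\|_{X_0}\le C\varepsilon^{n-3/2}$. If $n>2$, the corresponding factors are $\varepsilon^\kappa$ and $\varepsilon^{-\kappa}$. This proves the first estimate. The third follows from (3.4) and (3.7).

The second estimate holds with $X_0$ in place of $X$ by the choice of weights, since $I(A_Hw)$ is the linearised flux at $y=0$. It remains to check it for $Z$. We have $\|Z\|_*\le C$ by (3.3). If $n>2$, then
$$\mathcal AZ=t(\mathcal E_t-H_{tt}),\qquad\text{so}\qquad\|\mathcal AZ\|_{Y_0}\le C\varepsilon^{\sigma/3},\quad|I(\mathcal AZ)|\le C\varepsilon^{2n-1}.\tag{3.11}$$
If $n\le1$, then $\mathcal AZ=-\ell^{n-1/2}H_t'$ on $\{\zeta=1\}$, and $\|\ell^{n-1/2}tH_t'\|_*\le C$. Elsewhere $r\asymp1$, $Z=O_4(\rho)$ and $\bar h\varphi[Z]=O(\rho)$. This gives the second estimate.

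For $n\le1$, checking in the same way on $X_0$ and on $Z$ gives
$$\|v\|_{X_0}+\sum_{k=1}^4\|\bar hr^{k-1}\varphi^{(k)}/\rho\|\le C\|w\|_X.\tag{3.12}$$
For $n>1$, (3.12) holds with at most an additional factor $\varepsilon^{-\kappa}$.

Now $\Theta S(w)/\bar h$ is an analytic function, with uniformly bounded coefficients, of the quantities $r^kv^{(k)}/\bar h$ ($0\le k\le4$) and $r^{k-1}\varphi^{(k)}$ ($1\le k\le4$). It is affine in those with $k=4$. The others are bounded pointwise by (3.12), because $\rho\le\bar h$. Taylor's formula gives the required bound for the remainder of $S$ in $Y_0$. For $n>2$, the integral of this remainder over $y<0$ is the remainder of the flux at $y=0$, which is bounded in the same way.

For the last term of $\mathcal Q$, (3.7) shows that $w\mapsto(\bar h/r)\varphi[w]$ is bounded on $Y$. Hence
$$\|(\bar h/r)\varphi_t\|_Y\le C(\|w_t\|_Y+\|w/t\|_Y).$$
Since $|\partial(H+v)-H'|\le C(\bar h/r)\|w\|_X$, we obtain (3.10). ∎

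### 3.3 The outer operators

Away from the neck, $A_H$ is close to $\ell^{n(2-\alpha)}B_-$ on the left and to $B_+$ on the right, where
$$B_-=A_F,\qquad B_+=A_{Py^2/2}.$$
We regard these as operators in $\eta=|y|$, with the conditions (3.1) at the regular end. With $m=m_\pm$, let
$$|v|_\mu=\|\eta^{-\mu}v\|_{L^2(d\eta/\eta)},\qquad\|v\|_{\mathcal X_\mu}=\sum_{k\le4}|\eta^kv^{(k)}|_\mu,\qquad\|f\|_{\mathcal Y_\mu}=|\eta^{4-m}f|_\mu,$$
and let $N_\mu(v)=\|v\|_{\mathcal X_\mu}+\|\lambda v\|_{\mathcal Y_\mu}$.

**Lemma 7.** *There is $\delta_*>0$ such that the following holds for $|\arg\lambda|\le\frac\pi2+\delta_*$, with $f=(\lambda+B)v$.*

1. *If $B=B_+$, $n>1$ and $\mu=\mu_+$, then $N_\mu(v)\le C\|f\|_{\mathcal Y_\mu}$ whenever $N_\mu(v)$ is finite.*
2. *If $B=B_-$, $n>2$ and $\mu=\mu_-$, then likewise $N_\mu(v)\le C(\|f\|_{\mathcal Y_\mu}+|I(v)|)$.*
3. *If $B=B_-$, $n<2$, $1\le\mu\le\alpha-\kappa/2$ and $|\lambda|$ is large, then $\lambda+B:\mathcal X_\mu\to\mathcal Y_\mu$ is invertible and $N_\mu(v)\le C\|f\|_{\mathcal Y_\mu}$.*
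4. *If $B=B_+$, $n\le1$, $\mu=\mu_+$, and $v\in H^4$ equals $b\eta$ near $0$, then*
$$\|v-b\eta\|_{\mathcal X_\mu}+\|\lambda v\|_{\mathcal Y_\mu}+R^{1-\mu}|b|\le C\|f\|_{\mathcal Y_\mu},\qquad R=(1+|\lambda|)^{-1/(4-2n)}.$$

**Proof.** We use the local estimate for elliptic problems with a parameter [1], in the following form. Consider a fourth order operator $B$ on a unit interval with bounded coefficients. Suppose that its leading coefficient is Lipschitz, bounded away from zero and of small argument. Then $\|v\|_{H^4}+|\lambda|\|v\|_{L^2}$ on a smaller interval is bounded by the $L^2$ norms of $(\lambda+B)v$ and $v$, uniformly for $|\arg\lambda|\le3\pi/4$. The smaller interval may reach an end point where either pair of conditions in (3.1) holds. Rescaling and summing over dyadic intervals gives
$$N_\mu(v)\le C(\|f\|_{\mathcal Y_\mu}+|v|_\mu).\tag{3.13}$$

Up to relative errors $O(\eta^\sigma)$ in the coefficients, $B$ is a positive multiple of $\eta^{m-4}p(\eta\partial_\eta)$ for a polynomial $p$. In cases 1 and 2 we have $m>2$ and
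$$p(z)=z(z-1)(z-2)(z+m-3),\qquad\operatorname{Re}p(1+i\omega)=\omega^2+\omega^4.$$
Since $p(1-\kappa)>0$, it follows that $\operatorname{Re}p(1-\kappa+i\omega)\ge c(1+\omega^4)$ for small $\kappa$. In case 3, with $k=(\alpha-1)(2-\alpha)(3-\alpha)>0$,
$$p(z)=(z-\alpha)\big(z(z-1)(z-2)-k\big),\qquad\operatorname{Re}p(1+i\omega)=(\alpha-1)k+\omega^2+\omega^4.$$
The cubic factor vanishes at $\alpha-1$, and it is negative at $0$ and on $[1,2]$. So it has two roots in $(0,1)$ and one root larger than $2$. For later use, we note that for every $n$ the polynomial of $B_-$ has exactly two roots below $\mu_-$, counted with multiplicity.

Take $\mu=1-\kappa$ in cases 1 and 2, and $\mu=1$ in case 3. Let $v$ be supported in a small interval $(0,\eta_1)$. Two integrations by parts and Plancherel's theorem in $\log\eta$ give
$$\operatorname{Re}\,e^{i\vartheta}\!\int\eta^{3-m-2\mu}\,\bar v\,Bv\,d\eta\ge c\sum_{k\le2}|\eta^kv^{(k)}|^2_\mu\qquad(|\vartheta|\le\delta_*).$$
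We choose $\vartheta$ with $\operatorname{Re}(e^{i\vartheta}\lambda)\ge0$ and obtain $|v|_\mu\le C\|f\|_{\mathcal Y_\mu}$. For general $v$, a cut-off and the local estimate then give
$$N_\mu(v)\le C\big(\|f\|_{\mathcal Y_\mu}+\|v\|_{L^2(\eta>\eta_1/4)}\big).\tag{3.14}$$
The last term can be absorbed if $|\lambda|$ is large.

*Cases 1 and 2.* If the estimate failed, (3.14) and compactness would give a non-zero solution $v\in\mathcal X_\mu$ of $(\lambda+B)v=0$, with $I(v)=0$ in case 2. Write $Bv=(Gv''')'$, where $G>0$. The flux $Gv'''$ is $O(\eta^{m+\mu-3})$, so it vanishes at $0$. By the equation it is then $O(\eta^{\mu+1})$. We multiply the equation by $-\bar v''$ and integrate. The boundary terms at $0$ are $O(\eta^{2\mu-1})$, so
$$\lambda\int|v'|^2+\int G|v'''|^2=0.$$
Thus $v$ is a quadratic polynomial with $v(0)=0$. By (3.1), $v=0$ in case 1. In case 2, $v$ is a multiple of $F$, and it vanishes because $I(v)=0$. This is a contradiction.

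*Case 3.* The estimate has been proved for $\mu=1$. For $\mu>1$, let $R=|\lambda|^{-1/(1+\alpha)}$. Let $v_K$ be $v$ multiplied by a cut-off that equals $1$ on $(0,KR)$ and vanishes beyond $2KR$. On $\eta\geq KR/2$, the norm $|v|_\mu$ is at most $CK^{-1-\alpha}N_\mu(v)$. The local estimate therefore gives
$$\|(\lambda+B)v_K\|_{\mathcal Y_\mu}\le CE,\qquad E:=\|f\|_{\mathcal Y_\mu}+K^{-1-\alpha}N_\mu(v).$$
The estimate for $\mu=1$ yields $N_1(v_K)\le C(KR)^{\mu-1}E$. Considering $\eta<R$ and $\eta>R$ separately, we find
$$\|\lambda v_K\|_{\mathcal Y_\mu}\le CR^{1-\mu}N_1(v_K)\le CK^{\mu-1}E.$$
Since $p$ has no zeros on $\operatorname{Re}z=\mu$, Plancherel's theorem gives $|v_K|_\mu\le C\|Bv_K\|_{\mathcal Y_\mu}\le CK^{\mu-1}E$ when $KR$ is small. By (3.13), $N_\mu(v)\le CK^{\mu-1}E$. Taking $K$ large, and then $|\lambda|$ large, proves the estimate.

For $\mu=1$, solvability follows from the coercivity above and the Lax-Milgram lemma. We use a weight that is constant near the regular end, where $v'=0$ is imposed and $v'''=0$ is the natural condition. Solvability extends to the other values of $\mu$ by the method of continuity, after conjugating by the weights.

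*Case 4.* Multiplication by $-\bar v''$ gives
$$|\lambda|\int|v'|^2+\int\eta^{2n}|v'''|^2\le C\|f\|_{\mathcal Y_\mu}|\eta^2v''|_\mu .$$
We apply Hardy's inequality once from $\eta=L$, which uses $n>1/2$, and twice from $\eta=0$. It shows that $\int\eta^{2n}|v'''|^2$ controls $|\eta^k(v-b\eta)^{(k)}|_\mu^2$ for $k\le2$. The bound for $b$ follows from $v(L)=0$ if $|\lambda|\le1$. Otherwise it follows by averaging $b=v'-(v'-b)$ over $\eta\asymp R$. The remaining terms are bounded by applying (3.13) to $v$ minus a cut-off of $b\eta$ at the scale $R$. ∎

### 3.4 The resolvent at a fixed time

We write $\lambda=\nu\ell^{2n-4}$, so that $\nu$ is the frequency in the units of the neck. We take $\delta_1$ so small that $\lambda$ and $\lambda\ell^{-n(2-\alpha)}$ lie in the sector of Lemma 7 whenever $|\arg\nu|\le\frac\pi2+\delta_1$.

**Lemma 8.** *There exist $\Lambda\geq1$, $\delta_0>0$ and finitely many points $\nu_k\ne0$, possibly none, with $\operatorname{Re}\nu_k\ge0$ and the following property. Given open discs $D_k$ centred at $\nu_k$, the operator*
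$$\mathcal R(\nu)=(\nu\ell^{2n-4}+\mathcal A)^{-1}:Y\to X$$
*exists and is uniformly bounded for $|t|$ large, provided that*
$$|\arg t|\le\delta_1/2,\qquad|\arg\nu|\le\tfrac\pi2+\delta_0,\qquad|\lambda t|\ge\Lambda,\qquad\nu\notin\textstyle\bigcup_kD_k.$$

**Proof.** At a fixed time, $\lambda+\mathcal A$ is Fredholm of index zero. It is thus enough to prove
$$\|w\|_X\le C\|f\|_Y,\qquad f=(\lambda+\mathcal A)w.\tag{3.15}$$
Let $N(w)=\|w\|_{X_0}+\|\lambda w\|_{Y_0}$.

*Step 1: Reduction to the neck.* Let $\vartheta_\pm$ be cut-offs supported in $\pm y\ge K\varepsilon$ and equal to $1$ for $\pm y\ge2K\varepsilon$. By (3.3), on their supports $A_H$ differs from the outer operators by $O(K^{-\sigma})$, as a map from $X_0$ to $Y_0$. We fix $K$ large and apply Lemma 7 to $\vartheta_\pm w$, with $b=0$ in case 4. Case 3 applies if $\Lambda$ is large, because $\ell^{n(2-\alpha)}$ is a constant multiple of $1/t$ for $n<2$. The local estimate controls the commutators and the rest of $w$, and Lemma 6 controls $\mathcal A-A_H$. We obtain
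$$N(w)\le C\big(\|f\|_{Y_0}+\varepsilon^{-5/2}\|w\|_{L^2(|y|<3K\varepsilon)}+\varepsilon^{\mu_--2}|I(w)|\big),\tag{3.16}$$
where the last term is present only if $n>2$.

*Step 2: The limit problem.* Put $y=\varepsilon\xi$ and $\omega=\ell/\varepsilon$, and divide $w$ by $\varepsilon^2$. As $\varepsilon\to0$, the homogeneous equation becomes
$$(\omega^{2n-4}\nu+A_{U_\omega})w=0\ \text{ on }\mathbb R,\qquad U_\omega(\xi)=\omega^2U(\xi/\omega).\tag{3.17}$$
We denote by $X_0(\mathbb R)$ and $Y_0(\mathbb R)$ the spaces on the line whose weights have $\varepsilon=1$.

First let $\nu=0$. In the variable $\log(-\xi)$, (3.17) is a decaying perturbation of an equation with constant coefficients. That equation has two characteristic roots below $\mu_-$ and two above. So the solutions that belong to $X_0$ near $-\infty$ form a two-dimensional space.

Translations, dilations and multiples of $U_\omega$ have constant flux. Hence $U_\omega'$ and $\alpha U_\omega-\xi U_\omega'$ are solutions, and by Lemma 1 they span this space. The second one grows like $\xi^2$ at $+\infty$. The kernel in $X_0(\mathbb R)$ is therefore trivial if $n>1$, and is spanned by $U_\omega'$ if $n\le1$.

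Now let $\nu\ne0$ and $|\arg\nu|<\frac\pi2+\delta_1$. We apply (3.16) to a compactly supported function of $\xi$, let $\varepsilon\to0$, and use density. This shows that the operator in (3.17), from $X_0(\mathbb R)\cap Y_0(\mathbb R)$ to $Y_0(\mathbb R)$, has closed range and finite-dimensional kernel. It also shows that the operator is injective for large $|\nu|$. Multiplying $\omega$ by a positive number amounts to a dilation of $\xi$, so these properties hold for all $\omega$ in a sector.

We use the following fact (see [11]). For a holomorphic family of operators with closed range and finite-dimensional kernel on a planar domain, the set where injectivity fails is either discrete or the whole domain. For fixed $\nu$, this set of values of $\omega$ is invariant under dilations. So it is empty or the whole sector. Consequently the set $\Sigma$ of non-zero eigenvalues $\nu$ does not depend on $\omega$. The same fact, applied in $\nu$, shows that $\Sigma$ is discrete in the open sector. It is also bounded.

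*Step 3: Compactness.* Consider a sequence of parameters with $|t|\to\infty$, $|\arg t|\le\delta_1/2$, $|\lambda t|\ge\Lambda$ and $|\arg\nu|\le\frac\pi2+\frac{\delta_1}2$. Suppose that $\nu$ tends to a limit $\nu_\infty\notin\Sigma$, possibly $0$ or $\infty$. We claim that (3.15) eventually holds along the sequence, with a fixed constant.

The claim implies the lemma. Indeed, the case $\nu_\infty=0$ gives (3.15) uniformly for $|\nu|\le\nu_0$, for some $\nu_0>0$. Only finitely many points of $\Sigma$ in the closed sector satisfy $|\nu|\ge\nu_0$. We choose $\delta_0$ so as to exclude those with negative real part, and call the others $\nu_k$.

To prove the claim, we first show that
$$N(w)\le C\|(\lambda+\mathcal A)w\|_{Y_0}\tag{3.18}$$
under the following restrictions. If $n>2$, we require $I(w)=0$. If $n\le1$ and $\nu_\infty=0$, we require $w(\varepsilon\xi_1)=0$, where $\xi_1$ is fixed and so large that $U_\omega'(\xi_1)\ne0$.

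If (3.18) failed, we could take $N(w)=1$ and $\|f\|_{Y_0}\to0$ along a subsequence. By (3.16), the local norm of $w$ stays away from zero. Then $\nu$ is bounded, and the rescaled functions converge weakly to a non-zero solution of (3.17) in the spaces of Step 2. This is impossible. Thus (3.18) holds, and the claim follows whenever there is no restriction.

*Step 4: The trapped mass, $n>2$.* Write $w=\tilde w+cZ$ with $I(\tilde w)=0$. We integrate the equation over $y<0$ and use (3.5) and (3.11). This gives
$$|\lambda t||c|\le C(\|f\|_Y+\|\tilde w\|_{X_0}+|c|),$$
with $C$ independent of the sequence. For large $\Lambda$ the last term is absorbed. On the other hand, (3.18) gives
$$N(\tilde w)\le C\big(\|f\|_{Y_0}+\varepsilon^{\sigma/3}|\lambda t||c|\big).$$
Together these imply (3.15).

*Step 5: The displacement of the neck, $n\le1$ and $\nu\to0$.* A disturbance of frequency $\lambda$ penetrates the two outer regions up to the distances
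$$R_+=y_1(1+|\lambda|)^{-1/(4-2n)},\qquad R_-=y_1|\lambda t|^{-1/(1+\alpha)}\asymp\varepsilon|\nu|^{-1/(1+\alpha)}.$$
Both are much larger than $\varepsilon$. Let $\zeta_\lambda$ be a cut-off equal to $1$ on $[-R_-,R_+]$ and supported in $[-2R_-,2R_+]$. Set $Z_\lambda=\zeta_\lambda H'$. Since $A_HH'=\mathcal E'-H_t'$, we have
$$(\lambda+\mathcal A)Z_\lambda=\zeta_\lambda(\lambda H'-H_t')+[A_H,\zeta_\lambda]H'+\zeta\psi\big(\zeta_\lambda-a(Z_\lambda)\big)\mathcal E'.\tag{3.19}$$
By (3.7) and the definition of $a$, the last term carries an arbitrarily high power of $\varepsilon/\min R_\pm$, and is negligible below. The norm of the other terms in $Y$ is dominated by $r\asymp R_\pm$. It is at most a constant times
$$\Gamma:=\varepsilon^{-1}(\varepsilon/R_+)^{3/2-n}\ \text{ on the right},\qquad\varepsilon^{-1}(\varepsilon/R_-)^{1-\kappa}\ \text{ on the left}.$$
Because $n>1/2$, for small $\kappa$ we have
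$$\frac{3/2-n}{4-2n}<\frac13<\frac{1-\kappa}{1+\alpha}.$$
Since $\varepsilon/R_+\ge|\nu|^{1/(4-2n)}$, the left contribution is $o(\Gamma)$. The same powers bound $\|Z_\lambda-\zeta H'\|_{X_0}$, and $\|\zeta H'\|_X=\varepsilon^{1/2-n}\le C\Gamma$. Hence
$$\|Z_\lambda\|_X+\|(\lambda+\mathcal A)Z_\lambda\|_Y\le C\Gamma.$$
Moreover, the norm of (3.19) is $o(\Gamma)$ on each set $|y|\le C\varepsilon$. By (3.3), on $y>0$ the function (3.19) differs from $(\lambda+B_+)(P\zeta_\lambda y)$ by $o(\Gamma)$ in $Y$.

Write $w=\hat w+bZ_\lambda$ with $\hat w(\varepsilon\xi_1)=0$. By (3.18), $N(\hat w)\le C(\|f\|_Y+\Gamma|b|)$. It remains to prove that $\Gamma|b|\le C\|f\|_Y$.

Suppose instead that $\Gamma|b|=1$ and $\|f\|_Y\to0$. Then $N(\hat w)$ is bounded. Every weak limit of the rescaled $\hat w$ solves (3.17) with $\nu=0$ and vanishes at $\xi_1$, so it is zero. Thus the rescaled $\hat w$ tends to zero in $H^3_{loc}$. For any large $K$, consider on $y>0$ the function
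$$v=\vartheta_+\hat w+bP\zeta_\lambda y.$$
The preceding estimates give $\|(\lambda+B_+)v\|_Y\le CK^{-\sigma}+o(1)$, with $C$ independent of $K$. On $0<y<\varepsilon$ we have $(\lambda+B_+)v=\lambda bPy$, so the same bound holds for $\varepsilon^{\mu_+-2}\|(\lambda+B_+)v\|_{\mathcal Y_{\mu_+}}$. Case 4 of Lemma 7 now gives $\Gamma|b|\le CK^{-\sigma}+o(1)$. This is a contradiction for large $K$. ∎

### 3.5 The evolution problem

We use two time variables, $s=\log t$ and the time of the neck,
$$\tau=t\ell^{2n-4}/q,\qquad q=(1+\alpha)/\gamma.$$
Then $\tau$ is a constant multiple of $t^q$, and $d\tau/dt=\ell^{2n-4}$. We solve (3.8) in the sector $|\arg(\tau-\tau(T))|<\delta$. In the variable $s$ this is
$$D=\{\log T+q^{-1}\log(1+z):\ z\neq0,\ |\arg z|<\delta\}.\tag{3.20}$$
Let $d(s)$ be the distance to $\partial D$. For holomorphic $f$, and any of our norms $E$, we set
$$[f]_{E,\beta}=\sup_{s\in D}\ \varepsilon^{-\beta}\big(\|f\|_E+d^{1/2}\|\partial_sf\|_E\big).$$

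We now fix the remaining constants. Let $\mu'=\alpha-\kappa/2$. If $n<2$, then $B_-$ has compact resolvent in $\mathcal Y_{\mu'}$ by Lemma 7. Since $t\ell^\gamma$ is constant, we can choose $\beta\in(\sigma/5,\sigma/4)$ so that
$$B_c=t\ell^\gamma B_--(2-\mu_-+\beta)/\gamma$$
has no eigenvalue on the imaginary axis. If $n>2$, any $\beta$ in this interval will do.

Next we take $\delta$ small, with $5\delta<\delta_0$ and $4\delta/q<\delta_1$. For each $\nu_k$, one of the directions $e_k\in\{e^{i\delta},e^{-i\delta}\}$ satisfies $\operatorname{Re}(\nu_ke_k)>0$. This holds even if $\nu_k$ is purely imaginary, and it is the reason for using complex time. We take the discs $D_k$ with disjoint closures inside the sector of Lemma 8, and so small that $\operatorname{Re}(\nu e_k)>0$ on $\overline{D_k}$. Finally we take $T$ large.

**Lemma 9.** *There is a linear operator $\mathcal P$ such that $w=\mathcal Pf$ satisfies (3.1) and*
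$$[w]_{X,\beta}+[w_t]_{Y,\beta}+[\mathcal Lw-f]_{Y,\beta+\kappa/2}\le C[f]_{Y,\beta},$$
*with $C$ independent of $T$.*

**Proof.** Let $[f]_{Y,\beta}=1$. By Lemma 6, the bound for $w_t$ follows from the other two.

*Step 1: Frozen coefficients.* Let $\operatorname{Re}p>\log T-1$ and $|\operatorname{Im}p|<2\delta/q$. A subscript $p$ on a coefficient or an operator means that it is evaluated at $t=e^p$. Set
$$f_p(s)=e^{-(s-p)^2}f(s).$$
The norms of $Y$ at $s$ and at $p$ differ at most by a factor $Ce^{C|s-p|}$. Hence $\|f_p\|+d^{1/2}\|\partial_sf_p\|\le C\varepsilon_p^\beta$ on all of $D$, in the norm of $Y$ at $p$.

By Lemmas 6 and 8, the Riesz projections
$$\Pi_k=\frac1{2\pi i}\oint_{\partial D_k}\ell_p^{2n-4}\mathcal R_p(\nu)\,d\nu$$
are uniformly bounded on $Y$. Let $Q=1-\sum_k\Pi_k$. Then $\mathcal R_pQ$ extends holomorphically to the discs, and it is bounded there by the maximum principle.

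Let $\Lambda'=2\Lambda+1$. We apply Lemma 10 of Appendix 1 with $c_1=1$, the operators $\Lambda'+t_p\mathcal A_p$ and $t_pQ$, and the function $z\mapsto\mathcal R_p((z+\Lambda')/(q\tau_p))Q$. It gives a solution $W_0(s,p)$ of
$$t_p^{-1}(\partial_s+\Lambda')W_0+\mathcal A_pW_0=Qf_p.$$

For the remaining modes we regard $f_p$ as a function of $\tau$ and define
$$W_k=-\frac1{2\pi i}\oint_{\partial D_k}\mathcal R_p(\nu)\int_0^{e_k\infty}e^{-\nu z}f_p(\tau+z)\,dz\,d\nu.$$
The path stays in the sector, and the exponential decays along it. An integration by parts gives
$$\ell_p^{2n-4}\partial_\tau W_k+\mathcal A_pW_k=\Pi_kf_p.$$
Along the path, neither $|\tau+z|$ nor the distance to the boundary of the sector decreases. Also, $d$ is comparable to that distance divided by $|\tau|$. We can therefore estimate $\partial_sW_k$ by differentiating under the integral. It follows that $W_0$ and $W=W_0+\sum_kW_k$ satisfy
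$$\|W\|_X+d^{1/2}\|\partial_sW\|_X\le C\varepsilon_p^\beta$$
in the norm at $p$. They are holomorphic in $p$.

Put $w_1(s)=W(s,s)$. At $p=s$, both $t_p^{-1}\partial_s$ and $\ell_p^{2n-4}\partial_\tau$ equal $\partial_t$. Hence
$$\mathcal Lw_1=f+g/t,\qquad g=(\partial_pW-\Lambda'W_0)\big|_{p=s}.$$
Cauchy's estimate in $p$, in the norms of $X_0\times\mathbb C$ and $\|\cdot\|_*$, gives
$$[w_1]_{X,\beta}+[g]_{*,\beta}\le C.$$
It remains to find $w_2$, linear in $g$, with
$$[w_2]_{X,\beta}+[\mathcal Lw_2-g/t]_{Y,\beta+\kappa/2}\le C.$$
We then take $\mathcal Pf=w_1-w_2$. We write the estimates below for the functions themselves. Those for $d^{1/2}\partial_s$ follow by the product rule.

*Step 2: The central correction for $n>2$.* Let $w_2=b(t)H_t$, where
$$\dot b=I(g/t)/I(H_t),\qquad b(T)=0.$$
By (3.5), $\dot b=O(\varepsilon^\beta)$. Since $\beta<\gamma$, also $b/t=O(\varepsilon^\beta)$, which bounds $w_2=(b/t)Z$. Moreover,
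$$\mathcal Lw_2-g/t=(\dot bH_t-g/t)+b\,\mathcal E_t.$$
The bracket has zero integral over $y<0$. By (3.4), (3.5) and (3.9), the right-hand side is $O(\varepsilon^{\beta+\sigma/3})$ in $Y$.

*Step 3: The central correction for $n<2$.* The restriction of $g$ to $y<0$ is $O(\varepsilon^{2-\mu_-+\beta})$ in $\mathcal Y_{\mu'}$. We solve
$$\partial_su+t\ell^\gamma B_-u=g\qquad(y<0).$$
Dividing $u$ and $g$ by $\ell^{2-\mu_-+\beta}$ gives $\partial_s\tilde u+B_c\tilde u=\tilde g$, with $\tilde g$ bounded.

By Lemma 7, $B_c$ has finitely many eigenvalues with negative real part. Let $\Pi$ be their Riesz projection, and take
$$\Pi\tilde u(s)=-\int_0^\infty e^{zB_c}\Pi\tilde g(s+z)\,dz.$$
On the complement, Lemma 10 applies to $(z+B_c)^{-1}(1-\Pi)$ if $c_1$ and $\delta$ are small. Thus $u=O(\varepsilon^{2-\mu_-+\beta})$ in $\mathcal X_{\mu'}$.

Let $w_2=\chi u$ and $\bar u=\sum_{k\le4}|y^ku^{(k)}|$. Since $\chi$ vanishes to order seven, $|r^kw_2^{(k)}|\le C\bar u$. Hence $\|w_2\|_{X_0}\le C\varepsilon^\beta$. We have
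$$\mathcal Lw_2-g/t=-(1-\chi)g/t+(\mathcal A-A_H)w_2+\big\{\chi_tu+A_H(\chi u)-\ell^\gamma\chi B_-u\big\}.$$
The first two terms are $O(\varepsilon^{\beta+\sigma/2})$ by (3.9) and Lemma 6. By (3.3), the term in braces is bounded pointwise by $C(\varepsilon/r)^\sigma\bar u/\Theta$. Since $\mu'=\mu_-+\kappa/2$, its norm in $Y$ is at most
$$C\varepsilon^{\mu_--2+\kappa/2}\|u\|_{\mathcal X_{\mu'}}\le C\varepsilon^{\beta+\kappa/2}.\qquad∎$$

**Proof of Theorem 3.** Let $f^*(s)=\overline{f(\bar s)}$. Equation (3.8) and the norms are invariant under this involution. Replacing $\mathcal Pf$ by $\frac12(\mathcal Pf+(\mathcal Pf^*)^*)$, we may assume that $\mathcal P$ commutes with it.

The function $w=\mathcal Pf$ solves (3.8) if $f$ is a fixed point of
$$\Phi(f)=-\mathcal E-(\mathcal L\mathcal Pf-f)-\mathcal Q(\mathcal Pf).$$
Both $\sigma/3$ and $2\beta-2\kappa$ exceed $\beta+\kappa/2$. So (3.4), (3.10), Cauchy's estimate and Lemma 9 give $[\Phi(f)]_{Y,\beta+\kappa/2}\le C$ on the ball $[f]_{Y,\beta}\le2$. On this ball $\Phi$ is holomorphic, and
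$$[\Phi(f)]_{Y,\beta}\le C\ell(T)^{\kappa/2}.$$
For large $T$ it is therefore a contraction of the closed unit ball. By uniqueness the fixed point satisfies $f=f^*$, so $w$ is real for real $t>T$.

For these times, (3.12) gives
$$v=O_3(\varepsilon^{\beta-\kappa}\bar h),\qquad\varphi'=O_2(\varepsilon^\beta).$$
Since $\varphi$ vanishes near the end points, $y\mapsto x_0+y+\varphi$ is a diffeomorphism onto $[0,1]$, and $\varphi=O(\varepsilon^\beta)$. Thus (3.6) defines a positive function. Its even extension is continuous in time with values in $H^4(-1,1)$, and solves (1.1)-(1.2). The equation is uniformly parabolic on bounded time intervals, so $h$ is smooth for $t>T$.

The three limits follow from (3.3), with $x_*=x_0+\varphi(0,t)$. Since $H+v\asymp\bar h$, the minimum is attained where $|y|\le C\varepsilon$. There $H+v=V(1+O(\varepsilon^{\beta-\kappa}))$, which gives the formula for $\min h$. Finally we move the origin of time to $T+1$. This changes $\ell$ only by a factor $1+O(1/t)$. ∎

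## Appendix 1. Evolution equations in the domain (3.20)

For a fixed Banach space $E$, we write $[f]_E=\sup_D(\|f\|_E+d^{1/2}\|f'\|_E)$, where now $f'=\partial_sf$.

**Lemma 10.** *Let $X\subset Y$ be Banach spaces, let $B:X\to Y$ and $Q:Y\to Y$ be bounded, and let $c_1>0$. Suppose that $R(\lambda):Y\to X$ is holomorphic and bounded by $K$ on the sector $|\arg(\lambda+c_1)|\le\frac\pi2+3\delta$, and that $(\lambda+B)R(\lambda)=Q$. Then there is a linear map $f\mapsto w$ between holomorphic functions on $D$ such that*
$$w'+Bw=Qf,\qquad[w]_X\le CK[f]_Y.$$
*The constant $C$ depends only on $c_1$, $\delta$ and $q$. Holomorphic dependence on parameters is preserved.*

**Proof.** Let $\mathcal C$ be the boundary of the sector, oriented upwards, and set
$$G(z)=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda z}R(\lambda)\frac{d\lambda}\lambda.$$
For $|\arg z|\le2\delta$ we have, as operators from $Y$ to $X$,
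$$\|G(z)\|+|z|\|G'(z)\|\le CKe^{-c|z|}.$$
For small $z$, this is seen by moving the contour to $|\lambda|\ge1/|z|$, which produces the residue $R(0)$. Also $G'+BG=0$. As an operator on $Y$, $R(\lambda)$ is $O(1/|\lambda|)$, so closing the contour to the right gives $G(0)=-R(0)$. With $s_0=\log T$, the function
$$w(s)=R(0)f(s)+\int_{s_0}^sG(s-s')f'(s')\,ds'$$
is therefore holomorphic and solves the equation. Its derivative is $w'=\int_{s_0}^sG'(s-s')f'(s')\,ds'$.

We integrate along the real axis, and then along a segment of angle $\pm2\delta$ that ends at $s$. The domain $D$ is convex, because the angle of its upper boundary decreases from $\delta$ to $0$. Thus $d$ is concave, and on this path
$$d(s')\ge c\min\{1,|s'-s_0|,|s-s'|\}.$$
Let $[f]_Y=1$. Then $\|w\|_X\le CK$. The part of the integral for $w'$ with $|s-s'|\ge d(s)/2$ is bounded by $CKd(s)^{-1/2}$. In the remaining part we integrate by parts and use $\|f''\|_Y\le Cd(s)^{-3/2}$. This gives the same bound. ∎

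## Appendix 2. Analysis of the equation (1.4)

**Proof of Lemma 1.** We use the transformation of [9], written for general $n$:
$$u=U^{\frac{n-2}3}U',\qquad v=U^{\frac{2n-1}3}U'',\qquad d\xi=U^{\frac{n+1}3}dz.$$
It gives $\dot U=uU$ and
$$\dot u=v+\frac{n-2}3u^2,\qquad\dot v=1+\frac{2n-1}3uv.\tag{A2.1}$$
While $u\le0<v$ we have $\dot v\le1$, so an orbit with increasing $u$ cannot blow up in this quadrant.

*The case $n<2$.* The only critical point $(u_*,v_*)$ has $u_*<0<v_*$, and it corresponds to the exact solution $c_0(-\xi)^\alpha$. Its Jacobian has determinant $-(2n-1)v_*<0$ and positive off-diagonal entries. So it is a saddle. The components of its unstable eigenvector have the same sign, and those of its stable eigenvector have opposite signs.

We take the unstable branch on which $\dot u,\dot v>0$. These inequalities persist, because (A2.1) is cooperative for $v>0$. As there is no other critical point, the orbit reaches $u=0$ at a finite $z$.

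Near the saddle, $u$ and $v$ are convergent power series in $e^{kz}$, where $k>0$ is the unstable eigenvalue. Thus, on a complex half-strip with $\operatorname{Re}z\to-\infty$,
$$\log U=u_*z+C_1+O(e^{k'z}),\qquad\log(-\xi)=u_*z/\alpha+C_2+O(e^{k'z})$$
for some $k'>0$. Inverting the second relation on a smaller half-strip gives the extension and the asymptotics at $-\infty$.

*The case $n>2$.* For large $K$ we solve
$$U(-K)=K,\qquad U'(\xi)=-1+\int_{-\infty}^\xi(\xi-\xi')\,U(\xi')^{-n}d\xi'$$
in a sector about $(-\infty,-K)$. On the set $|U'+1|\le1/4$ this is a contraction, with constant $O(K^{2-n})$. The solution satisfies $U=-\xi(1+O(|\xi|^{-\sigma}))$, and $v>0$ on the real axis. While $u<0$, we have $\dot u\ge v$ and $\dot v\ge1-Cv$. So this orbit also reaches $u=0$ at a finite $z$. For $n=3$ it is the separatrix of [9].

*The behaviour at $+\infty$.* In both cases $U$ reaches a positive minimum, with $U''>0$. From there on $U$ and $U''$ increase, so $U$ is global and grows at least quadratically. Since $2n>1$, $U''$ has a finite positive limit. The scaling $U\mapsto b^{3/(n+1)}U(\xi/b)$ makes this limit equal to $P$. For $n>2$, this determines $c_0$.

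We now solve $U''=P-\int_\xi^\infty U^{-n}$ in a sector about $(K,\infty)$, with the given values of $U(K)$ and $U'(K)$. On the set $|U''-P|\le P/10$ this is a contraction, with constant $O(K^{1-2n})$. It gives the holomorphic extension, with $U''=P+O(|\xi|^{1-2n})$. We integrate twice. If $n\le1$, the error in $U$ is $O(|\xi|^{3-2n}\log|\xi|)$. If $n>1$, we remove the linear term by a translation. In both cases the stated expansion follows. ∎

**Proof of Lemma 2.** Consider the system $F^nF'''=j$, $j'=mF$, with a constant $m\ge0$. Set
$$u=F^{\frac{n-2}3}j^{-\frac13}F',\quad v=F^{\frac{2n-1}3}j^{-\frac23}F'',\quad e=mF^{\frac{n+4}3}j^{-\frac43},\quad dx=F^{\frac{n+1}3}j^{-\frac13}dz.$$
Then $\dot F=uF$, $\dot j=ej$, and
$$\dot u=v+\frac{n-2}3u^2-\frac{eu}3,\qquad\dot v=1+\frac{2n-1}3uv-\frac{2ev}3,\qquad\dot e=\frac e3\big((n+4)u-4e\big).$$
The point $(u_*,v_*,0)$ has a two-dimensional stable manifold, transversal to $\{e=0\}$. On it we take a small arc in $\{e>0\}$ whose end points lie on the two stable branches of (A2.1).

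Each point of the arc defines a solution with initial values $F=j=1$, $F'=u$, $F''=v$, and with $m=e$. The orbit converges exponentially to the critical point. Hence $F$ vanishes at a finite point $x_1$ to the right, $j$ tends to a limit $J>0$, and
$$F=c_0J^{1/(n+1)}(x_1-x)^\alpha\big(1+O((x_1-x)^\sigma)\big).$$
The corresponding expansions of the derivatives follow from those of $u$ and $v$ and from the equation.

We now follow the solution to the left, as long as $F'<0$ and $j>0$. If $m>0$, one of these two quantities vanishes at a finite distance, because $F\ge1$. A zero of $j$ is transversal. So is a first zero of $F'$, since $F'$ is strictly convex while $j>0$. Thus the conditions "$F'$ vanishes first" and "$j$ vanishes first" define disjoint open subsets of the arc.

To see that neither subset is empty, let $F_*$ be the exact power solution with initial values $(1,u_*,v_*)$. Let $\eta$ be the distance travelled to the left. The difference $\Delta=F-F_*$ satisfies
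$$\Delta(0)=0,\qquad\Delta_{\eta\eta\eta}=F_*^{-n}-jF^{-n}.$$
Near the end of the arc where $u<u_*$ and $v>v_*$, both $\Delta_\eta$ and $\Delta_{\eta\eta}$ are initially positive. They remain positive because $j\le1$. Hence $F_\eta>0$, and $j$ vanishes first.

At the other end, $j\equiv1$, and the same argument gives $\Delta_{\eta\eta}\le-c<0$. Since $F_*''\to0$, the derivative $F_\eta$ vanishes at a finite distance. By continuity, $F'$ vanishes first at nearby points of the arc.

The arc is connected, so at one of its points $F'$ and $j$ vanish simultaneously. The solution extends evenly about that position. We move the position to the origin, and rescale $x$ and $F$ so that $x_1=x_0$ and $J=1$. Then $m\int_0^{x_0}F\,dx=1$, which proves the lemma. ∎
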